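\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathcal{S}^{d-1}}
\newcommand{\uu}{{\hat u}}
\newcommand{\vv}{{\hat v}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title[The Martin boundary in a weakly random environment]{The Martin boundary of random walks\\ in weakly random environments\\ in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Green's function and the positive harmonic functions of a nearest-neighbor walk, with drift or with killing, in an i.i.d.\ environment on $\Z^d$. For $d\geq4$ and low disorder, we show that in almost every environment the Green's function obeys the Ney--Spitzer asymptotics in all directions at once, up to a stationary factor at each endpoint. We deduce that the Martin boundary is a sphere and that all of its points are minimal. This identifies every positive harmonic function.
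\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

Write $U:=\{\pm e_1,\ldots,\pm e_d\}$ for the unit steps of $\Z^d$. To each site $x$ we attach a vector $\omega_x=(\pi(x,x+z))_{z\in U}$ of positive weights, which need not add up to one. The collection $\omega=(\omega_x)_{x\in\Z^d}$ is the \textit{environment}. Its law is $\PP$, the corresponding expectation is $\EE$, and the shifts are given by $(T_y\omega)_x:=\omega_{x+y}$. Our standing assumption is that
\begin{equation}\label{iid}
(\omega_x)_{x\in\Z^d}\mbox{ is i.i.d., and }\min_{z\in U}\pi(0,z)\geq\delta\mbox{ a.s.\ for some }\delta>0.
\end{equation}
The environment will be compared with deterministic weights $p:U\to(0,\infty)$ such that
\begin{equation}\label{gap}
\min_{\theta\in\R^d}\varphi(\theta)<1,\qquad\mbox{where}\quad\varphi(\theta):=\sum_{z\in U}p(z)\e^{\langle\theta,z\rangle}.
\end{equation}
We say that the \textit{disorder is at most $\epsilon$} if, for every $z\in U$,
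\begin{equation}\label{low}
\pi(0,z)\leq\e^{\epsilon}p(z)\ \mbox{ a.s.}\qquad\mbox{and}\qquad\EE\{\log\pi(0,z)\}\geq\log p(z)-\epsilon.
\end{equation}
Three standard models fit into this framework. In the last two, $\lambda>0$ and $V$ is a bounded, nonnegative i.i.d.\ field with a small mean.
\begin{itemize}
\item[(i)] \textit{Random walk in a random environment} (RWRE): $\omega_x$ is a probability vector which is uniformly close to a probability vector $p$ with nonzero mean.
\item[(ii)] \textit{Random walk killed by a random potential}: $\pi(x,x+z)=\e^{-\lambda-V(x)}/2d$.
\item[(iii)] The \textit{Anderson model} $-\Delta+V$ at the energy $-\lambda$ below its spectrum: $\pi(x,x+z)=(2d+\lambda+V(x))^{-1}$.
\end{itemize}

\subsection{The Martin boundary}

A nearest-neighbor path $\gamma=(x_0,\ldots,x_n)$ has length $|\gamma|:=n$, displacement $Y(\gamma):=x_n-x_0$ and weight $w(\gamma):=\prod_{i<n}\pi(x_i,x_{i+1})$. The \textit{quenched} and the \textit{averaged} Green's functions are
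$$G^\omega(x,y):=\sum_{\gamma:x\to y}w(\gamma)\qquad\mbox{and}\qquad G_a(y):=\EE\{G^\omega(0,y)\}.$$
A function $f$ is \textit{harmonic} if $f(x)=\sum_z\pi(x,x+z)f(x+z)$ for all $x$. A positive harmonic function is \textit{minimal} if the only positive harmonic functions below it are its multiples. The \textit{Martin boundary} is the set of pointwise limits of the kernels $G^\omega(\cdot,y)/G^\omega(0,y)$ as $|y|\to\infty$, with the topology of pointwise convergence.

Martin's representation theorem states that the points of the boundary are harmonic, and that every positive harmonic function is the integral of the minimal boundary points against a unique finite measure; see Chapter 7 of \cite{Woess}. The theorem is usually formulated for transient, irreducible, substochastic weights. It applies here when $\epsilon$ is small: if $\theta_*$ minimizes $\varphi$, then the conjugated weights $\pi(x,x+z)\e^{\langle\theta_*,z\rangle}$ add up to at most $\e^\epsilon\varphi(\theta_*)<1$. This also shows that $G^\omega$ and $G_a$ are finite.

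\subsection{Previous results on Green's functions and harmonic functions}

For each $\uu\in\Sp$ there is exactly one point $\theta_o(\uu)$ of the strictly convex surface $\{\varphi=1\}$ at which the outer normal is $\uu$. The map $\theta_o$ is analytic and injective. In the absence of disorder, it describes the boundary completely.

\begin{theorem}[Ney and Spitzer \cite{NS}]\label{NSthm}
Assume $d\geq2$, (\ref{gap}) and $\pi(x,x+z)\equiv p(z)$. There is a positive continuous function $c_o$ such that, for every $x$,
$$G(x,y)=(1+o(1))\,c_o(\uu)\,|y|^{-(d-1)/2}\,\e^{-\langle\theta_o(\uu),y-x\rangle}\qquad\mbox{as }|y|\to\infty,$$
where $\uu=y/|y|$. The Martin boundary consists of the functions $\e^{\langle\theta_o(\uu),\cdot\rangle}$, and all of them are minimal.
\end{theorem}

Agmon \cite{Agmon} and Murata and Tsuchida \cite{MT} obtain the corresponding results for periodic elliptic operators. There, the exponentials get multiplied by periodic functions.

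In a random environment, Zerner \cite{Zerner1,Zerner2} proves shape theorems which give the Green's function up to a factor $\e^{o(|y|)}$. When $d\geq4$, the exponential rates can be identified by second moment arguments. Flury \cite{Flury} and Zygouras \cite{Zyg1} show that the quenched and the averaged rates agree for weak random potentials. Ioffe and Velenik \cite{IV} prove that the ratio of the two point-to-hyperplane partition functions converges, and that the endpoint is diffusive. For ballistic RWRE, Yilmaz \cite{Yil1} proves that the two large deviation rate functions agree near the velocity, and Bazaes, Mukherjee, Ram\'irez and Saglietti \cite{BMRS} enlarge the region of equality at low disorder. In the direction of the velocity, Berger, Cohen and Rosenthal \cite{BCR} give a local limit theorem in $\ell^1$ with a stationary prefactor.

Less is known about harmonic functions. For RWRE in $d\geq4$, Yilmaz \cite{Yil2} constructs one for each fixed small tilt. Groathouse, Janjigian and Rassoul-Agha \cite{GJR} construct generalized Busemann functions and Gibbs measures for a wide class of walks in random potentials. These are existence results, and they do not say whether there are other harmonic functions. To decide this, one has to follow $G^\omega(x,y)/G^\omega(0,y)$ along \textit{every} sequence $y\to\infty$, including sequences that are chosen by looking at $\omega$. To our knowledge, it has been open whether Theorem \ref{NSthm} has a counterpart for any of the models (i)--(iii) with nondegenerate disorder and $d\geq2$.

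\subsection{The main result}

\begin{theorem}\label{main}
Assume $d\geq4$ and (\ref{gap}). There is an $\epsilon_o=\epsilon_o(p)>0$ with the following property. If (\ref{iid}) holds and the disorder is at most $\epsilon_o$, then there exist
\begin{itemize}
\item[$\bullet$] an analytic injection $\theta:\Sp\to\R^d$ and a continuous $c_a:\Sp\to(0,\infty)$,
\item[$\bullet$] random continuous functions $\uu\mapsto h_\uu(\omega)$ and $\uu\mapsto h^*_\uu(\omega)$ from $\Sp$ to $(0,\infty)$, with $\EE\{h_\uu\}=\EE\{h_\uu^*\}=1$,
\end{itemize}
such that the statements below hold for $\PP$-a.e.\ $\omega$.
\begin{itemize}
\item[(a)] For every $x\in\Z^d$, as $|y|\to\infty$ and with $\uu=y/|y|$,
\begin{align*}
G_a(y-x)&=(1+o(1))\,c_a(\uu)\,|y|^{-(d-1)/2}\,\e^{-\langle\theta(\uu),y-x\rangle},\\
G^\omega(x,y)&=(1+o(1))\,h_\uu(T_x\omega)\,h^*_\uu(T_y\omega)\,G_a(y-x).
\end{align*}
\item[(b)] Let $|y_n|\to\infty$. The kernels $G^\omega(\cdot,y_n)/G^\omega(0,y_n)$ converge if and only if $y_n/|y_n|$ converges to some $\uu$. The limit is then
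$$K_\uu(x):=\e^{\langle\theta(\uu),x\rangle}\,{h_\uu(T_x\omega)}/{h_\uu(\omega)}.$$
The map $\uu\mapsto K_\uu$ is a homeomorphism from $\Sp$ onto the Martin boundary.
\item[(c)] Every $K_\uu$ is minimal. The positive harmonic functions are exactly the functions $\int K_\uu\,\nu(\mathrm{d}\uu)$, where $\nu$ is a nonzero finite measure on $\Sp$, and $\nu$ is unique.
\end{itemize}
\end{theorem}

\begin{corollary}\label{liouville}
Suppose in addition that $\sum_z\pi(0,z)=1$ a.s. Then, for $\PP$-a.e.\ $\omega$, every positive harmonic function with $f(x)\leq\e^{o(|x|)}$ is constant.
\end{corollary}

\noindent\textbf{Some remarks.}
\begin{itemize}
\item[1.] The null set in Theorem \ref{main} does not depend on the direction. In the language of polymers, the Busemann functions exist in all directions simultaneously and are continuous. By contrast, the Busemann process of the planar inverse-gamma polymer has a dense set of discontinuities \cite{BFS}.
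\item[2.] In model (iii), part (c) lists all positive solutions of $(-\Delta+V)f=-\lambda f$. Since $\epsilon_o$ does not depend on $\delta$, potentials that are high but rare are allowed in (ii) and (iii).
\item[3.] Part (a) cannot be extended to $d=2,3$, where Zygouras \cite{Zyg2} shows that the quenched and the averaged decay rates differ for random potentials. We do not determine the Martin boundary in these dimensions, or at high disorder.
\item[4.] The idea of the proof comes from \cite{Yil1}: tilt the averaged law into a renewal process, and bound the moments of the normalized quenched weight by using that two tilted paths rarely meet when $d\geq4$. The decomposition of the averaged weights is that of \cite{Flury,Zyg1,IV}. For directed polymers, factorizations into two endpoint terms go back to Sinai \cite{Sinai} and Vargas \cite{Vargas}; see \cite{JL} for a recent result. What we add is a factorization with a polynomial error in a high $L^m$ norm, uniformly in the direction. This is strong enough for a union bound over all endpoints.
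\end{itemize}

\section{Proof of the main result}\label{proofsec}

\subsection{Outline}

The ratio $G^\omega(0,y)/G_a(y)$ is the mean of a normalized weight under the averaged law of a path from $0$ to $y$. In Subsections \ref{regsec} and \ref{avsec}, we show that this path is made of nearly independent pieces. The central estimate, Lemma \ref{Lm}, says that the environment far from both endpoints has little effect on the ratio, even in $L^m(\PP)$ with $m$ large. Its proof occupies Section \ref{Lmsec}. Taking it for granted, we construct $h$ and $h^*$ and factorize the ratio in Subsection \ref{facsec}. The Martin boundary is identified in Subsection \ref{marsec}.

Until Subsection \ref{marsec}, and again in Section \ref{Lmsec}, we only consider directions in the cap
$$\mathcal{C}:=\{\uu\in\Sp:\langle\uu,e_1\rangle\geq1/(2\sqrt d)\}.$$
The same arguments apply with any $z\in U$ in place of $e_1$, and the interiors of these $2d$ caps cover the sphere. We call $\ell(x):=\langle x,e_1\rangle$ the \textit{level} of $x$. Constants $c,C\in(0,\infty)$ never depend on $\uu\in\mathcal{C}$. We will decrease $\epsilon_o$ finitely many times, in a way that depends only on $p$.

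\subsection{Some preliminaries regarding regenerations}\label{regsec}

All constants in this subsection depend only on $p$. A time $k$ is a \textit{regeneration time} of a finite or infinite path $(x_i)$ if $\ell(x_i)<\ell(x_k)$ for all $i<k$, and $\ell(x_i)\geq\ell(x_k)$ for all $i\geq k$. We single out four classes of finite paths from the origin, according to their set of regeneration times:
$$\mathcal{I}:\ \{0,|\gamma|\}\mbox{ with }|\gamma|\geq1,\qquad\mathcal{L}:\ \{|\gamma|\},\qquad\mathcal{R}:\ \{0\},\qquad\mathcal{N}:\ \emptyset.$$
The path of length zero belongs to both $\mathcal{L}$ and $\mathcal{R}$. Cutting at the regeneration times, we can write each finite path from the origin which is not in $\mathcal{N}$, in a unique way, as a concatenation of \textit{pieces}: one from $\mathcal{L}$, then $k\geq0$ from $\mathcal{I}$, then one from $\mathcal{R}$. Every such concatenation arises. Distinct pieces take their steps from disjoint sets of levels. Hence $\EE\{w(\cdot)\}$ is multiplicative over the pieces.

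Let $p(\gamma)$ be the product of $p$ over the steps of $\gamma$. The homogeneous walk with step law $p(z)\e^{\langle\theta_o(\uu),z\rangle}$ has a drift that is a positive multiple of $\uu$. The next lemma is the deterministic case of results in \cite{SZ,Sznitman}.

\begin{lemma}\label{homog}
For $\uu\in\mathcal{C}$, the probability that this walk has no regeneration time in $(0,n)$ is at most $C\e^{-cn}$. Moreover, $p(\gamma)\e^{\langle\theta_o(\uu),Y(\gamma)\rangle}$ is a probability on $\mathcal{I}$, under which the mean of $Y$ is a positive multiple of $\uu$.
\end{lemma}

\begin{proof}
The drift of the level is bounded below on $\mathcal{C}$. Whenever the walk reaches a new maximal level, it has probability at least $c$ of never going below that level. On the event that it does go below, the time needed to do so and then to reach a new maximum has a uniform exponential tail. This gives the first claim. The measure in the second claim is the law of the path between consecutive regeneration times, so the law of large numbers identifies the direction of its mean.
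\end{proof}

\begin{lemma}\label{tilt}
If $\epsilon_o$ is small, there is an analytic injection $\theta:\mathcal{C}\to\R^d$ with $|\theta-\theta_o|\leq C\epsilon_o$ such that the weights
$$q(\gamma)=q_\uu(\gamma):=\EE\{w(\gamma)\}\,\e^{\langle\theta(\uu),Y(\gamma)\rangle}$$
form a probability on $\mathcal{I}$, under which the mean $b$ of $Y$ is a positive multiple of $\uu$. Furthermore, for some $\kappa>0$,
\begin{gather}
\sum_{\gamma\in\mathcal{I}\cup\mathcal{L}\cup\mathcal{R}\cup\mathcal{N}}q(\gamma)\e^{\kappa|\gamma|}\leq C,\label{tail}\\
q(\gamma\in\mathcal{I}:Y(\gamma)=v)\geq c\quad\mbox{for }v\in\{e_1,\,2e_1,\,e_1\pm e_2,\ldots,e_1\pm e_d\}.\label{minor}
\end{gather}
\end{lemma}

\begin{proof}
By (\ref{low}) and Jensen's inequality,
\begin{equation}\label{compare}
\e^{-\epsilon_o|\gamma|}p(\gamma)\leq\EE\{w(\gamma)\}\leq\e^{\epsilon_o|\gamma|}p(\gamma).
\end{equation}
A path of length $n$ in one of the four classes has no regeneration time in $(0,n)$, and neither does any extension of it. By Lemma \ref{homog}, the sum of $p(\gamma)\e^{\langle\theta_o(\uu),Y(\gamma)\rangle}$ over such paths is at most $C\e^{-cn}$. Therefore,
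$$\Psi(\theta):=\sum_{\gamma\in\mathcal{I}}\EE\{w(\gamma)\}\e^{\langle\theta,Y(\gamma)\rangle}$$
is analytic in a ball of fixed radius around $\theta_o(\uu)$. In that ball, it is within $C\epsilon_o$ in the $C^2$ norm of the function $\Psi_o$ obtained by putting $p(\gamma)$ in place of $\EE\{w(\gamma)\}$.

Consider the system $\Psi(\theta)=1$, $\nabla\Psi(\theta)=s\uu$ in the unknowns $(\theta,s)$. By Lemma \ref{homog}, the same system for $\Psi_o$ has a solution with $\theta=\theta_o(\uu)$ and $s>0$. Its Jacobian there is invertible. Indeed, a vector $(a,t)$ in the kernel satisfies $\langle a,\uu\rangle=0$ and $\mathcal{H}a=t\uu$, where the Hessian $\mathcal{H}$ of $\Psi_o$ is positive definite. This forces $a=0$ and $t=0$. The inverse is bounded on $\mathcal{C}$ by compactness. The inverse function theorem now provides a solution for $\Psi$ within distance $C\epsilon_o$, which depends analytically on $\uu$. The map $\theta$ is injective because $\uu$ is the direction of $\nabla\Psi(\theta(\uu))$.

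The bound (\ref{tail}) follows from the first paragraph. For (\ref{minor}), apply (\ref{compare}) to the paths with steps $(e_1)$, $(e_1,-e_1,e_1,e_1)$ and $(\pm e_i,e_1)$.
\end{proof}

\subsection{The averaged Green's function}\label{avsec}

Let $S_k$ be the sum of the displacements of $k$ independent pieces from $\mathcal{I}$ with law $q$, and put
$$u(v):=\sum_{k\geq0}q(S_k=v),\qquad Z:=q(\mathcal{L}),\qquad Z^*:=q(\mathcal{R}).$$
Note that $u\leq1$, that $u$ vanishes at negative levels, and that $1\leq Z,Z^*\leq C$.

\begin{lemma}\label{renewal}
We have $u(v)\leq C(1+\ell(v))^{-(d-1)/2}$ whenever $\ell(v)\geq0$. Moreover, there is a positive continuous function $c_1$ on $\mathcal{C}$ such that, as $|y|\to\infty$ with $\uu=y/|y|\in\mathcal{C}$,
\begin{align}
u(v)&=(1+o(1))\,c_1(\uu)|y|^{-(d-1)/2},&&\mbox{uniformly in }|v-y|\leq|y|^{1/3},\label{uasym}\\
\e^{\langle\theta(\uu),v\rangle}G_a(v)&=(1+o(1))\,ZZ^*c_1(\uu)|y|^{-(d-1)/2},&&\mbox{uniformly in }|v-y|\leq\tfrac12|y|^{1/3}.\label{Gasym}
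\end{align}
\end{lemma}

\begin{proof}
By (\ref{tail}) and (\ref{minor}), the local central limit theorem holds uniformly in $\uu$. That is,
$$\sup_v\left|k^{d/2}q(S_k=v)-g\big((v-kb)/\sqrt k\big)\right|\to0,$$
where $g$ is the centered Gaussian density with the covariance of $Y$. In particular, $q(S_k=v)\leq Ck^{-d/2}$. If $S_k=v$, then one half of the sum is at distance at least $|v-kb|/2$ from its mean. We apply Chebyshev's inequality to that half and the last bound to the other half, and get
\begin{equation}\label{local}
q(S_k=v)\leq Ck^{-d/2}\min\{1,k|v-kb|^{-2}\}.
\end{equation}
By (\ref{tail}), the terms of $u(v)$ with $k\leq\ell(v)/(2\ell(b))$ add up to at most $C\e^{-c\ell(v)}$. Summing (\ref{local}) over the remaining $k$ proves the first claim.

In the setting of (\ref{uasym}), put $k_o:=|y|/|b|$. For large $|y|$, the same two bounds show that the terms with $|k-k_o|>M|y|^{1/2}$ contribute at most $CM^{-1}|y|^{-(d-1)/2}$. The other terms form a Riemann sum. Letting $M\to\infty$, we obtain (\ref{uasym}) with $c_1:=|b|^{(d-1)/2}\int_\R g(sb)\,\mathrm{d}s$. Finally,
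$$\e^{\langle\theta(\uu),v\rangle}G_a(v)=\sum_{\gamma\in\mathcal{L},\,\gamma'\in\mathcal{R}}q(\gamma)q(\gamma')\,u\big(v-Y(\gamma)-Y(\gamma')\big)+q(\gamma\in\mathcal{N}:Y(\gamma)=v),$$
so (\ref{Gasym}) follows from (\ref{uasym}) and (\ref{tail}).
\end{proof}

We will use three probability measures on paths.
\begin{itemize}
\item[$\bullet$] Under $Q=Q^\uu$, the path starts at the origin. It consists of a piece from $\mathcal{L}$ with law $q/Z$, followed by infinitely many pieces from $\mathcal{I}$ with law $q$, all independent.
\item[$\bullet$] Under $Q^*$, the path ends at the origin. It consists of a piece from $\mathcal{R}$ with law $q/Z^*$, preceded by infinitely many pieces from $\mathcal{I}$ with law $q$, all independent.
\item[$\bullet$] The \textit{bridge} $Q_y$ gives mass $\EE\{w(\gamma)\}/G_a(y)$ to each path $\gamma$ from $0$ to $y$.
\end{itemize}
Whenever $Q_y$ appears, it is understood that $|y|$ is large, $\uu=y/|y|\in\mathcal{C}$ and $n:=\ell(y)$.

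Call a path from $0$ to $y$ \textit{regular} if it is not in $\mathcal{N}$ and its pieces have length at most $n/10$. For a regular path, let $\gamma^-$ be the part up to the first regeneration at a level $\geq n/2$. Let $\gamma^+$ be the part after the last regeneration at a level $\leq n/2$. Every step from a level below $n/2$ lies in $\gamma^-$, and every other step lies in $\gamma^+$. Define $\gamma^-$ in the same way under $Q$, and $\gamma^+$ under the translate $Q^{*,y}$ of $Q^*$ by $y$.

\begin{lemma}\label{bridge}
There are $c_2,C_2>0$, depending only on $p$, such that
\begin{itemize}
\item[(a)] $Q_y(\mbox{not regular})\leq C\e^{-c_2n}$, and $Q_y(\e^{s|\gamma|})\leq Cn^d\e^{C_2sn}$ for $0\leq s\leq\kappa$;
\item[(b)] $Q_y(\mbox{regular},\gamma^-=\sigma)\leq CQ(\gamma^-=\sigma)$ and $Q_y(\mbox{regular},\gamma^+=\sigma)\leq CQ^{*,y}(\gamma^+=\sigma)$ for every $\sigma$.
\end{itemize}
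\end{lemma}

\begin{proof}
By (\ref{Gasym}), $Q_y(\gamma)\leq Cn^{(d-1)/2}q(\gamma)$. A path from $0$ to $y$ has at most $n$ pieces from $\mathcal{I}$. For one such piece, (\ref{tail}) and Jensen's inequality give $q(\e^{s|\gamma|})\leq\e^{C_2s}$. Summing over the number of pieces, and using (\ref{tail}) for a piece longer than $n/10$ or a path in $\mathcal{N}$, we get (a).

If the path is regular, then $\gamma^-$ ends at a level $\leq0.6n$. The pieces from $\mathcal{I}$ that follow it must therefore gain at least $0.3n$ levels. By Lemma \ref{renewal}, the total $q$-weight of the regular continuations of $\sigma$ is at most $Cn^{-(d-1)/2}$. Since $q(\sigma)=ZQ(\gamma^-=\sigma)$, this proves the first bound in (b). The second one is obtained by starting from the other end.
\end{proof}

\subsection{Factorization of the quenched Green's function}\label{facsec}

Let $N_\gamma(x)$ be the number of steps that $\gamma$ takes from $x$, and let $w_x(\gamma)$ be the product of their weights. For $A\subset\Z^d$, set
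$$W_A(\gamma):=\prod_{x\in A}\frac{w_x(\gamma)}{\EE\{w_x(\gamma)\}}.$$
The factors are independent and have mean one. We call $A$ \textit{admissible} for a path measure $\mu$ if $\mu$-a.e.\ path takes finitely many steps from $A$. In that case $\mu(W_A)$ is a function of $\omega$ with mean one. For $A'\subset A$, its conditional expectation given $(\omega_x)_{x\in A'}$ is $\mu(W_{A'})$. Observe that
$$G^\omega(0,y)=G_a(y)\,Q_y(W_{\Z^d}).$$
Put $H_r:=\{\ell<r\}$ and $H_r^*:=\{\ell>-r\}$. Fix $m:=400d$, and write $\|\cdot\|_m$ for the norm of $L^m(\PP)$.

\begin{lemma}\label{Lm}
Let $\epsilon_o$ be small, let $\mu$ be one of $Q$, $Q^*$ and $Q_y$, and let $A$ be admissible.
\begin{itemize}
\item[(a)] $\|\mu(FW_A)\|_m\leq C\mu(F^2)^{1/2}$ for every function $F\geq0$ of the path.
\item[(b)] For $1\leq r\leq r'$,
$$\|Q(W_{H_{r'}})-Q(W_{H_r})\|_m+\|Q^*(W_{H^*_{r'}})-Q^*(W_{H^*_r})\|_m\leq Cr^{-1/8}.$$
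For $1\leq r\leq n/2$,
$$\|Q_y(W_{\Z^d})-Q_y(W_{H_r\cup(y+H_r^*)})\|_m\leq Cr^{-1/8}.$$
\item[(c)] $\PP(\mu(W_A)<t)\leq C\e^{-c(\log t)^2}$ for $0<t<1$.
\end{itemize}
\end{lemma}

\begin{remark}
The proof of Lemma \ref{Lm} is postponed to Section \ref{Lmsec}.
\end{remark}

By part (b), the limits
$$h_\uu:=\lim_{r\to\infty}Q(W_{H_r})\qquad\mbox{and}\qquad h^*_\uu:=\lim_{r\to\infty}Q^*(W_{H_r^*})$$
exist in $L^m(\PP)$, with errors at most $Cr^{-1/8}$. They have mean one, are bounded in $L^m(\PP)$, and inherit the bound in part (c).

Let $\sigma_r$ denote the part of a path up to its first regeneration at a level $\geq r$. Under $Q$, it consists of the initial piece and at most $r$ further pieces. By (\ref{tail}),
\begin{equation}\label{sigma}
Q(|\sigma_r|^2)\leq Cr^2\qquad\mbox{and}\qquad Q(|\sigma_r|>r^2)\leq C\e^{-cr^2}.
\end{equation}
The same holds under $Q^*$ for the part $\sigma_r^*$ after the last regeneration which is at least $r$ levels below the endpoint.

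\begin{lemma}\label{cont}
We have $\|h_\uu-h_\vv\|_m+\|h^*_\uu-h^*_\vv\|_m\leq C|\uu-\vv|^{1/9}$ on $\mathcal{C}$. Both processes have versions that are a.s.\ continuous and strictly positive on all of $\mathcal{C}$.
\end{lemma}

\begin{proof}
The weight $W_{H_r}$ depends on the path only through $\sigma_r$, and $Q^\uu(\sigma_r=\sigma)=q_\uu(\sigma)/Z$. The logarithmic derivative of this probability in $\uu$ is at most $C(1+|\sigma|)$. Integrate along the arc from $\uu$ to $\vv$, and apply Minkowski's inequality and Lemma \ref{Lm}(a) with $F=1+|\sigma_r|$. By (\ref{sigma}),
$$\|Q^\uu(W_{H_r})-Q^\vv(W_{H_r})\|_m\leq Cr|\uu-\vv|.$$
Hence $\|h_\uu-h_\vv\|_m\leq C(r^{-1/8}+r|\uu-\vv|)$, and we take $r=\lceil|\uu-\vv|^{-8/9}\rceil$.

Since $1/9-(d-1)/m>1/10$, Kolmogorov's criterion gives a version that is H\"older continuous of order $1/10$. Suppose that its H\"older constant is at most $M$ and that it vanishes somewhere. Then, for every $s>0$, it is at most $Ms^{1/10}$ at some point of a fixed $s$-net with $Cs^{1-d}$ points. By Lemma \ref{Lm}(c), the probability of this tends to zero with $s$. The proof for $h^*$ is identical.
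\end{proof}

From now on we use these versions.

\begin{lemma}\label{factor}
For $\uu=y/|y|\in\mathcal{C}$ and $|y|$ large,
$$\frac{G^\omega(0,y)}{G_a(y)}=(1+\eta_y(\omega))\,h_\uu(\omega)\,h^*_\uu(T_y\omega)+E_y(\omega),$$
where $\sup_\omega|\eta_y(\omega)|\to0$ as $|y|\to\infty$, and $\|E_y\|_{m/2}\leq C|y|^{-1/60}$.
\end{lemma}

\begin{proof}
Take $r:=\lfloor|y|^{1/7}\rfloor$ and $A:=H_r\cup(y+H_r^*)$. Let $\mathcal{E}$ be the event that $\sigma_r$ and $\sigma_r^*$ exist and have length at most $r^2$. By Lemma \ref{bridge} and (\ref{sigma}), $Q_y(\mathcal{E}^c)\leq C\e^{-cr^2}$. Parts (a) and (b) of Lemma \ref{Lm} then give
\begin{equation}\label{trunc}
\|Q_y(W_{\Z^d})-Q_y(W_A;\mathcal{E})\|_m\leq Cr^{-1/8}.
\end{equation}
On $\mathcal{E}$, the path consists of $\sigma_r$, some pieces from $\mathcal{I}$, and $\sigma_r^*$. For possible values $\sigma,\sigma^*$ of length at most $r^2$, identified with their translates, (\ref{uasym}) and (\ref{Gasym}) yield
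\begin{align*}
Q_y(\sigma_r=\sigma,\sigma_r^*=\sigma^*)&=\frac{q(\sigma)q(\sigma^*)\,u(y-Y(\sigma)-Y(\sigma^*))}{\e^{\langle\theta(\uu),y\rangle}G_a(y)}\\
&=(1+o(1))\,Q(\sigma_r=\sigma)\,Q^*(\sigma_r^*=\sigma^*).
\end{align*}
This is uniform in $\sigma$ and $\sigma^*$ because $2r^2\leq|y|^{1/3}$. The steps from $H_r$ lie in $\sigma_r$, and those from $y+H_r^*$ lie in $\sigma_r^*$. Since all terms are positive,
$$Q_y(W_A;\mathcal{E})=(1+\eta_y)\,Q(W_{H_r};|\sigma_r|\leq r^2)\,\big[Q^*(W_{H_r^*};|\sigma_r^*|\leq r^2)\circ T_y\big]$$
with $\eta_y$ as required. By Lemma \ref{Lm} and (\ref{sigma}), the last two factors are within $Cr^{-1/8}$ of $h_\uu$ and $h^*_\uu\circ T_y$ in $L^m(\PP)$. Combine this with (\ref{trunc}) and H\"older's inequality, and note that $r^{-1/8}\leq C|y|^{-1/60}$.
\end{proof}

\subsection{Identification of the boundary}\label{marsec}

\begin{proof}[Proof of Theorem \ref{main}]
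\quad

\noindent\textit{(a) The asymptotics.} Fix $x$, and let $\uu=y/|y|$ stay in a compact subset of the interior of $\mathcal{C}$. The formula for $G_a$ is (\ref{Gasym}), with $c_a:=ZZ^*c_1$. The direction $\vv$ of $y-x$ satisfies $|\vv-\uu|\leq C|x|/|y|$. Consider the events
$$|E_{y-x}(T_x\omega)|>|y|^{-1/120},\qquad|h^*_\vv(T_y\omega)-h^*_\uu(T_y\omega)|>|y|^{-1/120},$$
$$h^*_\uu(T_y\omega)<|y|^{-1/240}.$$
Their probabilities are $O(|y|^{-5d/3})$ by Lemmas \ref{factor}, \ref{cont} and \ref{Lm}(c), respectively. This is summable over $y\in\Z^d$, so a.s.\ only finitely many of these events occur. In addition, $\uu\mapsto h_\uu(T_x\omega)$ is uniformly continuous and bounded away from zero. Applying Lemma \ref{factor} to $y-x$ in the environment $T_x\omega$, we conclude that
\begin{equation}\label{qasym}
G^\omega(x,y)=(1+o(1))\,h_\uu(T_x\omega)\,h^*_\uu(T_y\omega)\,G_a(y-x).
\end{equation}
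In particular, $G^\omega(x,y)/G^\omega(0,y)\to K_\uu(x)$ whenever $|y|\to\infty$ and $y/|y|\to\uu$.

It remains to check that the objects built in different caps agree. Let $\uu$ be interior to two caps. The two values of $\theta(\uu)$ coincide, since $G_a(y-x)/G_a(y)\to\e^{\langle\theta(\uu),x\rangle}$ as $y/|y|\to\uu$. By (\ref{Gasym}) and continuity, so do the two values of $c_a(\uu)$. The two versions of $K_\uu$ are limits of the same sequence, so the quotient of the two versions of $h_\uu$ is shift invariant. It is constant by ergodicity, and it equals one because both versions have mean one. If $\uu$ is the direction of a lattice point $y$, then (\ref{qasym}) shows that the quotient of the two versions of $h^*_\uu$, evaluated at $T_{jy}\omega$, tends to one as $j\to\infty$. By stationarity, it equals one a.s. Continuity extends these identities to the whole overlap.

Finally, suppose $\theta(\uu)=\theta(\vv)$. Then $|\theta_o(\uu)-\theta_o(\vv)|\leq C\epsilon_o$. When $\epsilon_o$ is small, this places $\uu$ and $\vv$ in a common cap, where $\theta$ is injective.

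\smallskip
\noindent\textit{(b), (c) The boundary.} By (a) and the compactness of the sphere, the Martin boundary is $\{K_\uu:\uu\in\Sp\}$, and $\uu\mapsto K_\uu$ is continuous.

Choose $M$ such that the event $\{M^{-1}\leq h_\uu\leq M\mbox{ for all }\uu\}$ has positive probability. Each $T_z$ with $z\in U$ is ergodic, so a.s.\ $T_{jz}\omega$ belongs to this event for infinitely many $j\geq1$. Along these $j$,
\begin{equation}\label{growth}
C(\omega)^{-1}\e^{j\langle\theta(\vv),z\rangle}\leq K_\vv(jz)\leq C(\omega)\e^{j\langle\theta(\vv),z\rangle}\qquad\mbox{for all }\vv\in\Sp.
\end{equation}
Suppose that $K_\uu=\int K_\vv\,\nu(\mathrm{d}\vv)$. By (\ref{growth}), the integral $\int\e^{j\langle\theta(\vv)-\theta(\uu),z\rangle}\nu(\mathrm{d}\vv)$ stays bounded along a sequence $j\to\infty$. Hence $\langle\theta(\vv)-\theta(\uu),z\rangle\leq0$ for $\nu$-a.e.\ $\vv$. This holds for every $z\in U$, and $\theta$ is injective. Therefore $\nu$ is the unit mass at $\uu$.

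Applied to point masses, this shows that $\uu\mapsto K_\uu$ is injective, which completes the proof of (b). Applied to the measure on the minimal points that represents $K_\uu$, it shows that $K_\uu$ is minimal. The rest of (c) is Martin's representation theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
Write $f=\int K_\vv\,\nu(\mathrm{d}\vv)$. By (\ref{growth}) and the growth assumption, $\langle\theta(\vv),z\rangle\leq0$ for all $z\in U$ and $\nu$-a.e.\ $\vv$. So $\nu$ is carried by $\{\theta=0\}$, which has at most one point. Thus all such $f$ are proportional, and the constant function is one of them.
\end{proof}

\section{The $L^m$ estimate}\label{Lmsec}

We now prove Lemma \ref{Lm}. As in \cite{Yil1}, moments in the environment become expectations over independent copies of the path, which interact only where they meet.

\subsection{Some preliminaries regarding two paths}

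Say that $\gamma$ and $\gamma'$ \textit{share} $x$ if both of them take a step from $x$, and put
$$J(\gamma,\gamma'):=\sum_{x\ \mathrm{shared}}\big(N_\gamma(x)+N_{\gamma'}(x)\big).$$
By (\ref{low}) and Jensen's inequality, $w_x(\gamma)/\EE\{w_x(\gamma)\}\leq\e^{2\epsilon_oN_\gamma(x)}$. Given several paths, use this bound at the sites that are shared by at least two of them, and integrate out all other sites. The result is
\begin{equation}\label{replica}
\EE\Big\{\prod_{i=1}^kW_{A_i}(\gamma^i)\Big\}\leq\exp\Big\{2\epsilon_o\sum_{i<j}J(\gamma^i,\gamma^j)\Big\}
\end{equation}
for any sets $A_i$ from which the paths take finitely many steps.

For $B\subset\Z^d$ and a path measure $\mu$, define
$$\chi_B(\gamma):=\mu(\gamma':\gamma'\mbox{ shares a site of }B\mbox{ with }\gamma).$$

\begin{lemma}\label{late}
Let $r\geq1$, and let $(\mu,B)$ be one of $(Q,\{\ell\geq r\})$, $(Q^*,\{\ell\leq-r\})$ and $(Q_y,\{r\leq\ell\leq n-r\})$. Then $\mu(\chi_B^m)^{1/m}\leq Cr^{-1/2}$.
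\end{lemma}

\begin{proof}
Consider $Q$. By Lemma \ref{renewal} and (\ref{tail}), the probability that the path regenerates at a site $v$ with $\ell(v)\geq0$ is at most $C(1+\ell(v))^{-(d-1)/2}$. A step from $x$ belongs either to the initial piece, which then has length at least $|x|$, or to a piece that starts at some $v$ and has length at least $|x-v|$. By (\ref{tail}) again,
\begin{equation}\label{visit}
Q(N_\gamma(x)>0)\leq C\ell(x)^{-(d-1)/2}\qquad\mbox{when }\ell(x)\geq1.
\end{equation}
Let $n_j$ be the number of steps taken from level $j$. They all belong to a single piece. Sum over the level at which this piece starts, and bound the probability of regenerating at that level by one. This gives
$$Q(n_j>s)\leq q(\gamma\in\mathcal{L}:|\gamma|>s)+\sum_{i\geq1}q(\gamma\in\mathcal{I}:\ell(Y(\gamma))\geq i,|\gamma|>s)\leq C\e^{-cs}.$$
By (\ref{visit}), $\chi_B\leq C\sum_{j\geq r}j^{-(d-1)/2}n_j$. Since $d\geq4$, Minkowski's inequality proves the claim. The argument for $Q^*$ is the same, with the levels counted downwards.

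For $Q_y$, we may assume $r\leq n/2$. By Lemma \ref{bridge}(b), on the set of regular paths the bound on $n_j$ persists, and (\ref{visit}) holds with $\min\{\ell(x),n-\ell(x)\}$ in place of $\ell(x)$. Since $\chi_B\leq1$, paths that are not regular add at most $C\e^{-c_2n/m}$ to the norm.
\end{proof}

\subsection{A renewal argument}

The next lemma uses joint regeneration levels, as do \cite{RAS,BZ,Yil1}.

\begin{lemma}\label{two}
There is a $\beta>0$, depending only on $p$, such that $(\mu\times\mu)(\e^{\beta J})\leq C$ when $\mu$ is $Q$, $Q^*$ or $Q_y$.
\end{lemma}

\begin{proof}
We start with $Q$. In this case, all constants depend only on $p$. Let $l_0<l_1<\cdots$ be the levels at which both paths regenerate. Let $R_0$ be the total number of steps that they take before regenerating at $l_0$. For $k\geq1$, let $R_k$ be the total number of steps between their regenerations at $l_{k-1}$ and at $l_k$.

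\smallskip
\noindent\textit{Step 1: $l_0$ and $l_1-l_0$ have exponential tails.} Suppose that a path has been revealed up to a regeneration at a level $j'\leq j$. Let $j+O$ be its first regeneration level that is $\geq j$. Summing over the last regeneration level below $j$, we see from (\ref{tail}) that the conditional probability of $\{O\geq s\}$ is at most $C\e^{-cs}$. By (\ref{minor}), that of $\{O=0\}$ is at least $c^{\,j-j'}$.

Reveal the two initial pieces. Call the path that ends higher the leader, and let $j$ be its level. A \textit{trial} consists of two moves. First, extend the other path to its first regeneration level $j+O'\geq j$. Then extend the leader to its first regeneration level $j+O'+O\geq j+O'$. If $O=0$, we have found a joint regeneration level. Otherwise, start a new trial from $j+O'+O$.

Given the past, $O+O'$ has a uniform exponential tail. The trial succeeds with probability at least $c^{s_o}/2$, where $s_o$ is chosen so that $O'\leq s_o$ with probability at least $1/2$. So for small $t>0$, the conditional mean of $\e^{t(O+O')}\mathbf{1}_{\{O>0\}}$ is bounded by a constant less than one. Summing over the number of trials shows that $l_0$ has an exponential moment. For $l_1-l_0$, add one piece to one of the paths and proceed in the same way.

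\smallskip
\noindent\textit{Step 2: $R_0$ and $R_1$ have exponential tails.} On $\{l_0=j\}$, $R_0$ is at most the total length $\Lambda_j$ of the two initial pieces and of the next $j$ pieces of each path. By (\ref{tail}) and Jensen's inequality, $\e^{2s\Lambda_j}$ has mean at most $\e^{Cs(j+1)}$ for $2s\leq\kappa$. By Step 1 and the Cauchy--Schwarz inequality, the mean of $\e^{sR_0}$ is at most $C\sum_j\e^{-cj+Cs(j+1)}$. This is bounded for small $s$. The same applies to $R_1$.

\smallskip
\noindent\textit{Step 3: the intersections.} Let $D_k\in\Z^{d-1}$ be the difference of the two regeneration points at level $l_k$. The pairs $(R_k,D_k-D_{k-1})$, $k\geq1$, are i.i.d.\ and independent of $(R_0,D_0)$. By (\ref{minor}), the law of $D_k-D_{k-1}$ dominates a fixed multiple of the step law of simple random walk on $\Z^{d-1}$. Conditioning on which steps come from this component, we find that $D_k-D_0$ takes any given value with probability at most $C(1+k)^{-(d-1)/2}$. As $d\geq4$, the Green's function of $(D_k)$ is bounded by a constant $C_3$.

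The paths can share a site with level in $[l_{k-1},l_k)$ only if $|D_{k-1}|\leq R_k$. Therefore,
$$\e^{\beta J}\leq\e^{\beta R_0}\prod_{k\geq1}(1+\zeta_k),\qquad\mbox{where}\quad\zeta_k:=(\e^{\beta R_k}-1)\mathbf{1}_{\{|D_{k-1}|\leq R_k\}}.$$
Given both paths up to level $l_j$, the conditional mean of $\sum_{k>j}\zeta_k$ is at most
$$C_3\,(Q\times Q)\big((\e^{\beta R_1}-1)(2R_1+1)^{d-1}\big).$$
By Step 2, this is at most $1/2$ when $\beta$ is small. Expand the product and condition successively, as in Khas'minskii's lemma. The terms with $i$ factors contribute at most $2^{-i}$, so the product has conditional mean at most $2$ given $(R_0,D_0)$. This proves the lemma for $Q$. Counting the levels downwards proves it for $Q^*$.

\smallskip
\noindent\textit{Step 4: the bridge.} Write $J=J^-+J^+$, where $J^-$ collects the sites of level below $n/2$. For two regular paths, $J^\pm$ is a function of their parts $\gamma^\pm$. By the Cauchy--Schwarz inequality and Lemma \ref{bridge}(b), such pairs contribute at most
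$$C\,(Q\times Q)(\e^{2\beta J})^{1/2}\,(Q^*\times Q^*)(\e^{2\beta J})^{1/2}.$$
For all other pairs we use $J\leq|\gamma|+|\gamma'|$. By the Cauchy--Schwarz inequality and Lemma \ref{bridge}(a), they contribute at most $Cn^d\e^{(2C_2\beta-c_2/2)n}$. Both terms are bounded once $\beta$ is decreased.
\end{proof}

\subsection{Proof of Lemma \ref{Lm}}

Assume $2m^2\epsilon_o\leq\beta$. Let $\gamma^1,\ldots,\gamma^m$ be independent with law $\mu$, and put $\Xi:=\exp\{2\epsilon_o\sum_{i<j}J(\gamma^i,\gamma^j)\}$. By H\"older's inequality and Lemma \ref{two},
\begin{equation}\label{Xi}
\mu^{\times m}(\Xi^2)\leq(\mu\times\mu)(\e^{2m^2\epsilon_oJ})\leq C.
\end{equation}

\begin{proof}[Proof of part (a)]
By (\ref{replica}), $\EE\{\mu(FW_A)^m\}\leq\mu^{\times m}(\Xi\prod_iF(\gamma^i))$. The Cauchy--Schwarz inequality and (\ref{Xi}) bound this by $C\mu(F^2)^{m/2}$.
\end{proof}

\begin{proof}[Proof of part (b)]
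Each of the three differences has the form $\mu(W_A(W_B-1))$. Here $A$ and $B$ are disjoint, and $B$ is contained in the corresponding set of Lemma \ref{late}. As $m$ is even,
\begin{equation}\label{expand}
\|\mu(W_A(W_B-1))\|_m^m=\mu^{\times m}\Big(\EE\Big\{\prod_{i=1}^mW_A(\gamma^i)\big(W_B(\gamma^i)-1\big)\Big\}\Big).
\end{equation}
Join $i$ and $j$ by an edge if $\gamma^i$ and $\gamma^j$ share a site of $B$. Let $\mathcal{D}$ be the event that the resulting graph has no isolated vertex. If $i$ is isolated, then $W_B(\gamma^i)-1$ is centered and independent of all other factors, so the inner expectation vanishes. On $\mathcal{D}$, expanding the product and using (\ref{replica}) bounds it in absolute value by $2^m\Xi$. By (\ref{Xi}), the right side of (\ref{expand}) is at most $C\mu^{\times m}(\mathcal{D})^{1/2}$.

On $\mathcal{D}$, color a spanning forest of the graph properly with two colors, and take $m/2$ vertices from the larger color class. This gives a set $I$ with $|I|=m/2$ and a map $\psi:I\to I^c$ such that each $i\in I$ is joined to $\psi(i)$. Fix $I$ and $\psi$, and condition on the paths with indices outside $I$. The remaining paths are independent, so the probability that these edges are present is
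$$\mu^{\times m}\Big(\prod_{i\in I}\chi_B(\gamma^{\psi(i)})\Big)\leq\mu(\chi_B^m)^{1/2}\leq Cr^{-m/4},$$
by H\"older's inequality and Lemma \ref{late}. The number of choices of $(I,\psi)$ depends only on $m$. Hence (\ref{expand}) is at most $Cr^{-m/8}$.
\end{proof}

For part (c), we follow an argument used for directed polymers and pinning models in \cite{CH,CTT}. It rests on the following standard consequence of Talagrand's convex distance inequality (Theorem 4.1.1 of \cite{Talagrand}). Let $\xi$ consist of finitely many independent random vectors, each taking values in a set of diameter at most $D$. If $f$ is convex and $L$-Lipschitz for the Euclidean norm, then
\begin{equation}\label{tal}
\PP(f(\xi)\leq a-s)\,\PP(f(\xi)\geq a)\leq\e^{-s^2/(4L^2D^2)}\qquad\mbox{for all }a\in\R\mbox{ and }s>0.
\end{equation}

\begin{proof}[Proof of part (c)]
By martingale convergence, it is enough to treat finite sets $A$, with constants that do not depend on $A$. For $x\in A$, put $\xi_x:=(\log\pi(x,x+z))_{z\in U}$. These vectors are independent, and they are bounded by (\ref{iid}) and (\ref{low}). Regard $f:=\log\mu(W_A)$ as a function of $\xi$. By Jensen's inequality,
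\begin{equation}\label{tangent}
f(\xi)\geq f(\xi')+\langle\Gamma(\xi'),\xi-\xi'\rangle,
\end{equation}
where $\Gamma_{x,z}$ is the mean number of steps from $x$ to $x+z$ under the measure $W_A\,\mathrm{d}\mu/\mu(W_A)$. Thus $|\Gamma|^2\leq\Theta/\mu(W_A)^2$, where $\Theta:=\sum_{x\in A}\mu(N_\gamma(x)W_A)^2$.

Since $\sum_xN_\gamma(x)N_{\gamma'}(x)\leq J(\gamma,\gamma')^2$, it follows from (\ref{replica}) and Lemma \ref{two} that
$$\EE\{\Theta\}\leq(\mu\times\mu)(J^2\e^{2\epsilon_oJ})\leq C.$$
By part (a) and the Paley--Zygmund inequality, $\PP(\mu(W_A)\geq1/2)\geq c$. Hence there is an $M$, not depending on $A$ or $\mu$, such that the set $\mathcal{A}:=\{\mu(W_A)\geq1/2,\ \Theta\leq M\}$ has probability at least $c/2$.

Let $\tilde f$ be the supremum of the right side of (\ref{tangent}) over $\xi'\in\mathcal{A}$. This function is convex and $2\sqrt M$-Lipschitz. It satisfies $\tilde f\leq f$ everywhere and $\tilde f\geq-\log2$ on $\mathcal{A}$. Applying (\ref{tal}) to $\tilde f$ with $a=-\log2$, we obtain
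$$\PP(f\leq-\log2-s)\leq C\e^{-cs^2}\qquad\mbox{for all }s>0.\qedhere$$
\end{proof}

\end{document}
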